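# Collapse of breathers for the modified KdV equation in a variable medium: global existence vs. blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $L^2$-subcritical equation
$$u_t+(u_{xx}-\lambda u+a(x)u^3)_x=0\quad\text{in }\mathbb R_t\times\mathbb R_x,$$
where $a$ is smooth, bounded and uniformly positive. We prove the following alternative.

1. *Global existence.* If $a$ is nondecreasing, every real $H^1$ solution exists for all positive times.
2. *Blow-up.* For every other $a$, an open set of data in $H^1(\mathbb R)$ leads to blow-up in finite positive time.

The first item is elementary, and the second is our contribution. In particular, the flow is global in both time directions only if $a$ is constant. The singularity is a breather which is stopped by the medium and then shrinks at the rate $\sqrt{T-t}$, while its mass tends to infinity. We determine the profile, the constant in the rate and, to leading order, the blow-up point.

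## 1. Introduction and Main Results

This work concerns the global Cauchy problem for the focusing modified Korteweg–de Vries equation (mKdV) in an inhomogeneous medium,
$$u_t+(u_{xx}-\lambda u+a(x)u^3)_x=0\quad\text{in }\mathbb R_t\times\mathbb R_x.\tag{1.1}$$
The unknown is real-valued and $\lambda\in\mathbb R$ is fixed. The cubic power is $L^2$-subcritical, and for constant $a$ all $H^1$ solutions are global and bounded [KPV]. We ask whether global existence survives when $a$ varies.

**Setting and hypotheses.** Throughout the paper,
$$a\in C^\infty(\mathbb R),\qquad \inf a>0,\qquad a^{(k)}\in L^\infty(\mathbb R)\ \text{ for all }k\ge0.\tag{1.2}$$
The mass and the energy are
$$M[u]:=\frac12\int u^2,\qquad E[u]:=\frac12\int(u_x^2+\lambda u^2)-\frac14\int au^4 .$$
The energy is conserved. The mass is associated with translation invariance, which is lost here, and one has
$$\frac{d}{dt}M[u]=-\frac14\int a'u^4.\tag{1.3}$$
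By the Gagliardo–Nirenberg inequality,
$$\|u_x\|_{L^2}^2\le K\big(M+M^3+\max(E,0)\big).\tag{1.4}$$
Hence a solution exists as long as its mass stays finite.

Equation (1.1) was studied by Muñoz [Mu1] for increasing, slowly varying coefficients, in order to describe the passage of a soliton through the medium. In that setting (1.3) has a sign, and [Mu1, Proposition 2.2] shows that the maximal interval of existence is $(t_-,+\infty)$ for some $-\infty\le t_-<0$. This leaves undecided whether $t_-$ can be finite, and what happens if $a$ is not monotone. To our knowledge, neither question has been answered.

For a local theory of KdV equations with variable coefficients, see [MTZ]. Solitons of mKdV in a linear potential are treated in [DJ, HPZ]; there the mass grows at most exponentially. With constant coefficients and a pure power nonlinearity, real $H^1$ solutions can blow up only if the power is at least five. We refer to [Me, MM, MMR] for the quintic case.

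**Breathers.** If $a$ is constant and $\lambda=0$, then $w=\sqrt{a/2}\,u$ solves
$$w_t=\mathcal K(w):=-(w_{xx}+2w^3)_x.\tag{1.5}$$
Given a scale $\beta>0$, an angle $\theta\in(0,\frac\pi2)$, a phase $\gamma\in\mathbb R/2\pi\mathbb Z$ and a center $\rho\in\mathbb R$, put $\alpha:=\beta\cot\theta$ and
$$B(\beta,\theta,\gamma,\rho)(x):=2\,\partial_x\arctan\Big(\frac\beta\alpha\,\frac{\sin(\alpha(x-\rho)+\gamma)}{\cosh(\beta(x-\rho))}\Big).\tag{1.6}$$
This is Wadati's breather [Wa, La]. It solves (1.5) when $\beta,\theta$ are constant and
$$\rho'=\beta^2\sigma(\theta),\qquad\gamma'=-\tfrac13\beta^3\sigma'(\theta),\qquad\text{where }\ \sigma(\theta):=1-3\cot^2\theta .\tag{1.7}$$
Note that $\sigma'>0$ and $\sigma(\frac\pi3)=0$. With $e(w):=w_x^2-w^4$, one has
$$\int B^2=4\beta,\qquad\int e(B)=-\frac43\beta^3\sigma(\theta).\tag{1.8}$$
So the breathers with $\theta=\frac\pi3$ are at rest, and they have zero energy at every scale.

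Breathers are stable solutions of (1.5), as shown by Alejo and Muñoz [AM1, AM2]. Their behavior under translation invariant perturbations of the nonlinearity is studied numerically in [HRSY].

### Main Results

Our first result characterizes the media for which the flow is global.

**Theorem 1.1 (Global existence vs. blow-up).** *Assume (1.2). All $H^1$ solutions of (1.1) are defined for all positive times if and only if $a'\ge0$. They are all defined for all negative times if and only if $a'\le0$. In particular, (1.1) defines a global flow on $H^1(\mathbb R)$ if and only if $a$ is constant.*

It follows from a precise description of a singular regime.

**Theorem 1.2 (Stable collapse of a breather).** *Assume (1.2). Let $x_0\le x_*$ be such that*
$$a'<0\ \text{ on }[x_0,x_*],\qquad \theta_0:=\frac\pi3\,\frac{a(x_0)}{a(x_*)}<\frac\pi2 .$$
*There exist $K,\beta_*>0$ with the following property. Let $\beta_0\ge\beta_*$, $\gamma_0\in\mathbb R$, and let $u_0\in H^1(\mathbb R)$ satisfy*
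$$\Big\|u_0-\sqrt{\tfrac{2}{a(x_0)}}\,B(\beta_0,\theta_0,\gamma_0,x_0)\Big\|_{L^2}<\beta_0^{1/4},\qquad E[u_0]<\beta_0^{9/4}.\tag{1.9}$$
*Then the solution of (1.1) with $u(0)=u_0$ blows up at a time $T\le K\beta_0^{-2}$. Moreover, there are a point $x_T$ and continuous functions $\beta(t),\gamma(t),\rho(t)$ such that the following holds as $t\uparrow T$.*

1. *Blow-up point. One has $\rho(t)\to x_T$, $\ a'(x_T)<0$, and $|x_T-x_*|\le K\beta_0^{-1/4}$.*
2. *Profile.*
$$\Big\|\sqrt{\tfrac{a(x_T)}2}\,\frac1{\beta(t)}\,u\Big(t,\rho(t)+\frac{\cdot}{\beta(t)}\Big)-B\big(1,\tfrac\pi3,\gamma(t),0\big)\Big\|_{H^1}\to0 .\tag{1.10}$$
3. *Rate.*
$$\frac1{\beta(t)^2}\sim\frac{16\pi}{9\sqrt3}\,\frac{|a'(x_T)|}{a(x_T)}\,(T-t).\tag{1.11}$$

*In particular, $\|u(t)\|_{L^2}$ and $\|u_x(t)\|_{L^2}$ are asymptotic to positive multiples of $(T-t)^{-1/4}$ and $(T-t)^{-3/4}$, respectively.*

*Remark 1.1 (On the set of data).* Conditions (1.9) are open in $H^1$. They hold for $u_0=\sqrt{2/a(x_0)}\,B(\beta_0,\theta_0,\gamma_0,x_0)$, since $\sigma(\theta_0)\ge0$ and (1.8) give $E[u_0]\le K\beta_0^2$. Hence blow-up occurs for some data in $C_c^\infty$.

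*Remark 1.2 (On the medium).* The coefficient may equal $1$ outside a short interval, and be arbitrarily close to $1$ in any $C^k$ norm. For $a(x)=\frac32+\frac12\tanh(\varepsilon x)$, which is of the type considered in [Mu1], Theorem 1.1 shows that $t_->-\infty$ does occur, for every $\varepsilon>0$.

*Remark 1.3 (The initial velocity need not be tuned).* Suppose that $a'<0$ on $[x_0,+\infty)$ and $a(+\infty)\le\frac23a(x_0)$. Then every $\theta_0\in[\frac\pi3,\frac\pi2)$ corresponds to some $x_*$. Thus a right-moving breather of any given angle collapses, provided it is narrow enough. We do not treat breathers launched to the left with a fixed angle $\theta_0<\frac\pi3$.

**Main ideas in the proof.** By (1.3), a breather located where $a'<0$ gains mass at the rate $M'\simeq M^3$. A soliton cannot profit from this indefinitely, because the energy fixes its size. For a breather, (1.8) shows that the energy only forces $\theta$ to approach $\frac\pi3$. The breather therefore stays in the amplifying region. Averaging over the phase shows that $\theta/a(\rho)$ is an adiabatic invariant, and this locates the stopping point.

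The difficulty is to control the radiation during infinitely many oscillations. We remove the breather by a double Bäcklund transformation. This use of the transformation is due to Alejo and Muñoz [AM2], following Merle–Vega [MV] and Mizumachi–Pelinovsky [MP]. We also need its derivative in directions transverse to the mKdV flow, so we construct it in a real form adapted to that purpose.

The remainder is estimated by Kato's weighted mass identity [Ka], with a shrinking weight. At zero velocity, this identity controls only the derivative of the remainder. One linear term escapes this control, and we cancel it by a correction of the functional. The combination of an effective dynamical system, a virial estimate and a parameter bound drawn from the energy was used for solitons in [Mu2].

**Notation.** The letter $K$ denotes positive constants independent of $\beta_0$, $u_0$ and $t$. We write $f\simeq g$ if $K^{-1}g\le f\le Kg$. The $L^2$ norm is $\|\cdot\|$, and $\langle\cdot\rangle$ is the mean with respect to the phase.

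**Plan of this work.** Section 2 contains the local theory and the decomposition near breathers. Section 3 studies the effective dynamical system, and Section 4 shows that the solution obeys it. The main theorems are proved in Section 5. The Bäcklund transformation is constructed in Appendix A, and some averages are computed in Appendix B.

## 2. Preliminaries

### 2.1. The Cauchy problem

**Proposition 2.1 (Local well-posedness, cf. [KPV] and [Mu1, Proposition 2.1]).** *Equation (1.1) is locally well-posed in $H^1(\mathbb R)$, with a time of existence depending only on $\|u_0\|_{H^1}$. Higher Sobolev regularity persists, $E$ is conserved, and (1.3) holds. If the maximal time $T$ is finite, then $M[u(t)]\to+\infty$ as $t\uparrow T$.*

*Proof.* A change of frame removes $\lambda$ and replaces $a$ by $a(x-\lambda t)$. By the linear estimates of [KPV], the Airy group maps $H^1$ into the space normed by
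$$\|u\|_Y:=\|u\|_{L^\infty_tH^1}+\|u_{xx}\|_{L^\infty_xL^2_t}+\|u\|_{L^4_xL^\infty_t}+\|u_x\|_{L^6_tL^\infty_x}.$$
On an interval of length $\tau\le1$, Hölder's inequality gives $\|(au^3)_x\|_{L^1_tH^1}\le K\tau^{1/2}\|u\|_Y^3$. So the contraction and persistence arguments of [KPV] apply. The identities for $E$ and $M$ follow by approximation, and the last assertion follows from (1.4). ∎

### 2.2. Decomposition near the family of breathers

Fix a compact interval $\Lambda\subset(0,\frac\pi2)$. For $\delta_0>0$, let $\mathcal U$ be the set of $w\in L^2$ such that
$$\|w-\bar B\|<\delta_0\bar\beta^{1/2}\quad\text{for some }\bar B=B(\bar\beta,\bar\theta,\bar\gamma,\bar\rho)\text{ with }\bar\theta\in\Lambda.\tag{2.1}$$
This open set is invariant under the symmetries $w\mapsto\varepsilon w(x_1+\varepsilon\,\cdot)$.

**Proposition 2.2 (Removal of the breather).** *If $\delta_0$ is small, there are smooth maps*
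$$w\in\mathcal U\ \longmapsto\ \Phi\in H^2,\quad(\beta,\theta,\gamma,\rho),\quad X\in\mathbb R,$$
*which commute with the symmetries and have the following properties. Put*
$$v:=w-\Phi_x,\qquad B:=B(\beta,\theta,\gamma,\rho).$$

1. *Size of the remainder. One has $\|w\|^2=4\beta+\|v\|^2$ and $\|w-B\|\le K\|v\|$. For $\bar B$ as in (2.1),*
$$\|v\|+\bar\beta^{1/2}|\theta-\bar\theta|\le K\|w-\bar B\|,\qquad|X-\bar\rho|+|\rho-\bar\rho|\le K/\bar\beta .\tag{2.2}$$

2. *The mKdV direction. If $w\in H^\infty$, the derivative of $(\beta,\theta,X,\Phi,v)$ in the direction $\mathcal K(w)$ is*
$$\big(0,\ 0,\ \beta^2\sigma(\theta),\ -(\Phi_{xxx}+2w^3-2v^3),\ \mathcal K(v)\big).\tag{2.3}$$

3. *Other directions. Let $w\in\mathcal U\cap H^\infty$ satisfy $X=0$, $\beta\simeq1$ and $\|w\|_{H^1}\le K$. Then $\|\Phi\|_{H^2}\le K$, and the derivative of $\gamma$ in the direction $\mathcal K(w)$ is $-\frac13\beta^3\sigma'(\theta)+O(\|v\|)$. If a dot denotes the derivative in a direction $f\in H^\infty$, then*
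$$\|\dot\Phi\|_{H^1}+|\dot X|+|\dot\gamma|\le K\|f\|_{H^{-1}},\tag{2.4}$$
$$\begin{aligned}\dot\beta&=\frac12\int Bf+O(\|v\|\,\|f\|_{H^{-1}}),\\ \big(\beta^3\sigma(\theta)\big)^{\displaystyle\cdot}&=\frac32\int(B_{xx}+2B^3)f+O(\|v\|\,\|f\|_{H^{-1}}).\end{aligned}\tag{2.5}$$

4. *Localized trace formulas. Under the hypotheses of item 3, for every bounded Lipschitz function $\zeta$,*
$$\int\zeta\,(e(w)-e(v))=-\frac43\beta^3\sigma(\theta)\,\zeta(0)+O(\|\zeta'\|_{L^\infty}),\tag{2.6}$$
$$\int\zeta\,(wf-v\dot v)=2\dot\beta\,\zeta(0)+O(\|\zeta'\|_{L^\infty}\|f\|_{H^{-1}}).\tag{2.7}$$

*Proof.* See Appendix A. ∎

We use $X$ rather than $\rho$ as the position of the breather, because its velocity in (2.3) has no error term.

## 3. Study of the effective dynamical system

From now on, $x_0,x_*,\theta_0$ are as in Theorem 1.2, and
$$p:=-\frac{a'}{2a}.$$
Fix $\nu>0$ such that $p>0$ and $\theta_0\,a/a(x_0)<\frac\pi2$ on $I:=[x_0-\nu,x_*+\nu]$. Choose $\Lambda$ so that its interior contains all the values of $\theta_0\,a/a(x_0)$ on $I$.

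For $B=B(1,\theta,\gamma,0)$, define smooth functions $A_1(\theta,\gamma)$ and $A_2(\theta,\gamma)$ by
$$A_1=-\frac12\int B\,(3B_{xx}+2B^3),\qquad3\sigma A_1+\sigma'A_2=-\frac32\int(B_{xx}+2B^3)(3B_{xx}+2B^3).\tag{3.1}$$
We prove in Appendix B that
$$\langle A_1\rangle=\tfrac23(\theta\sigma'-\sigma),\qquad\langle A_2\rangle=-2\theta\sigma .\tag{3.2}$$
The parameters of the solution will satisfy
$$\begin{cases}\beta'=\beta^3\big[p(X)A_1(\theta,\gamma)+O(\beta^{-1/4})\big],\\ \theta'=\beta^2\big[p(X)A_2(\theta,\gamma)+O(\beta^{-1/4})\big],\\ \gamma'=\beta^3\big[-\frac13\sigma'(\theta)+O(\beta^{-1/4})\big],\\ X'=\beta^2\big[\sigma(\theta)+O(\beta^{-1})\big],\\ M\simeq\beta,\qquad M'\simeq M^3,\end{cases}\tag{3.3}$$
together with the initial conditions
$$M(0)\simeq\beta_0,\qquad|\theta(0)-\theta_0|+|X(0)-x_0|\le K\beta_0^{-1/4}.\tag{3.4}$$

**Lemma 3.1 (Adiabatic invariant and asymptotic behavior).** *Let $\beta_0$ be large. Let $\beta,\theta,\gamma,X,M$ be locally Lipschitz functions on $[0,T)$, with $X\in I$ and $\theta\in\Lambda$. Assume (3.4), and that (3.3) holds almost everywhere.*

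1. *Confinement. One has $T\le K\beta_0^{-2}$, and on $[0,T)$,*
$$\Big|\theta-\theta_0\frac{a(X)}{a(x_0)}\Big|\le K\beta_0^{-1/4},\qquad x_0-\frac\nu2\le X\le x_*+\frac\nu2.\tag{3.5}$$
2. *Collapse. If $M\to+\infty$ as $t\uparrow T$, then $\theta\to\frac\pi3$ and $X\to x_T$, where $|x_T-x_*|\le K\beta_0^{-1/4}$. Moreover, (1.11) holds.*

*Proof.* **1.** The bound on $T$ follows from $M'\simeq M^3$. Since $\sigma'>0$, there are smooth functions $\tilde A_j(\theta,\gamma)$, periodic in $\gamma$, such that
$$-\tfrac13\sigma'\,\partial_\gamma\tilde A_j=A_j-\langle A_j\rangle .$$
Put $Z_j:=p(X)\tilde A_j(\theta,\gamma)/\beta=O(\beta^{-1})$. By (3.3),
$$Z_j'=\beta^2p(X)(A_j-\langle A_j\rangle)+O(\beta^{7/4}).$$
Using (3.2), we obtain
$$\begin{aligned}(\log\beta-Z_1)'&=\beta^2p(X)\langle A_1\rangle+O(\beta^{7/4}),\\ (\theta-Z_2)'&=-2\beta^2p(X)\,\theta\sigma+O(\beta^{7/4}).\end{aligned}\tag{3.6}$$

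**2.** Let $J:=(\theta-Z_2)/a(X)$. Since $(1/a)'=2p/a$, the leading terms in $J'$ cancel, and
$$|J'|\le K\beta^{7/4}\le KM^{-5/4}M'.\tag{3.7}$$
Integration gives the first bound in (3.5). Therefore
$$X'=\beta^2\Big[\sigma\Big(\frac\pi3\,\frac{a(X)}{a(x_*)}\Big)+O(\beta_0^{-1/4})\Big].$$
The first term in brackets is strictly decreasing in $X\in I$ and vanishes at $x_*$. So $X'>0$ when $X\le x_0-\frac\nu4$, and $X'<0$ when $X\ge x_*+\frac\nu4$. This proves (3.5).

**3.** By (3.7), $J$ has a limit $J_T=\frac{\pi}{3a(x_*)}+O(\beta_0^{-1/4})$. Let $x_T\in I$ be defined by $J_Ta(x_T)=\frac\pi3$. Then $|x_T-x_*|\le K\beta_0^{-1/4}$.

Introduce the time $\tau$ by $d\tau=\beta^2dt\simeq dM/M$. If $M\to+\infty$, then $\tau\to+\infty$, and
$$\frac{dX}{d\tau}=\sigma(J_Ta(X))+o(1).$$
The function $\sigma(J_Ta(\cdot))$ is strictly decreasing on $I$ and vanishes at $x_T$. Hence $X\to x_T$ and $\theta\to\frac\pi3$.

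Finally, $\sigma'(\frac\pi3)=8/\sqrt3$, so $\langle A_1\rangle\to\frac{16\pi}{9\sqrt3}$. By (3.6),
$$\big(\beta^{-2}e^{2Z_1}\big)'\to-2p(x_T)\,\frac{16\pi}{9\sqrt3}.$$
Integrating from $t$ to $T$ gives (1.11). ∎

## 4. Description of the interaction breather–medium

Let $u$ be the solution with data satisfying (1.9), and let $[0,T)$ be its maximal forward interval. Put $w:=\sqrt{a/2}\,u$. Then
$$w_t+(\partial_x+p)\big[(\partial_x+p)^2w-\lambda w+2w^3\big]=0 .$$
In other words,
$$w_t=\mathcal K(w)+f,\qquad f:=-3(pw_x)_x-2pw^3+q_1w_x+q_0w,\tag{4.1}$$
where $q_1=\lambda-3p^2$ and $q_0=\lambda p-p''-3pp'-p^3$. Writing $M=M[u(t)]$, we also have
$$M=\int\frac{w^2}a,\qquad M'=2\int\frac pa\,w^4,\qquad E=\int\frac{e(w)}a+O(M).\tag{4.2}$$

**Proposition 4.1 (Dynamics up to the maximal time).** *If $\beta_0$ is large, then $w(t)\in\mathcal U$ for all $t\in[0,T)$. The quantities associated to $w(t)$ by Proposition 2.2 satisfy the hypotheses of Lemma 3.1, and*
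$$\|v(t)\|\le KM(t)^{1/4}.\tag{4.3}$$

The rest of the section is devoted to the proof. We assume first that $u_0\in H^\infty$. By (1.9),
$$\|w(0)-B(\beta_0,\theta_0,\gamma_0,x_0)\|\le K\beta_0^{1/4}.$$
So (2.2) gives (3.4), and also (4.3) at $t=0$. Let $[0,T^*)$ be the largest subinterval of $[0,T)$ on which
$$w\in\mathcal U,\qquad X\in I,\qquad\theta\in\Lambda,\qquad M\ge\tfrac12M(0),\qquad\|v\|\le M^{3/10}.\tag{4.4}$$
On this interval $\beta\simeq M$. We will show that $T^*=T$.

### 4.1. Rescaled variables

To estimate a time derivative at $t_0\in[0,T^*)$, set $\varepsilon:=1/M(t_0)$ and replace $w$ by
$$\varepsilon\,w\big(t_0+\varepsilon^3t,\ X(t_0)+\varepsilon x\big).$$
We keep the same letters and work at $t=0$, where now $M=1$, $X=0$ and $\beta\simeq1$. The rescaled coefficients satisfy
$$|a^{(k)}|\le K\varepsilon^k,\qquad|p^{(k)}|\le K\varepsilon^{k+1},\qquad p(0)\simeq\varepsilon .$$
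By (1.9) and (4.4), the rescaled energy is at most $K\varepsilon^{3/4}$. Thus (1.4) and Proposition 2.2 give
$$\|w\|_{H^1}+\|v\|_{H^1}+\|\Phi\|_{H^2}+|\rho|\le K.$$
Put $\delta:=\|v\|$. Then (4.4) and interpolation give
$$\delta\le\varepsilon^{1/5},\qquad\|w-B\|\le K\delta,\qquad\int|v|^3\le K\delta^{5/2},\qquad\int v^4+\int(w-B)^4\le K\delta^3.\tag{4.5}$$
The perturbation in (4.1) becomes
$$f=-3(pw_x)_x-2pw^3+O_{L^2}(\varepsilon^2),\qquad\|f\|_{H^{-1}}\le K\varepsilon .\tag{4.6}$$
In this section, dots denote derivatives in this direction $f$.

**Lemma 4.2 (Growth of the mass and sign of the velocity).** *In the rescaled variables,*
$$M'\simeq\varepsilon,\qquad X'=\beta^2\sigma(\theta)+O(\varepsilon),\qquad X'\ge-K\varepsilon^{3/5}.$$
*In particular, $M'\simeq M^3$ in the original variables.*

*Proof.* From (4.2) and (4.5),
$$M'=2\,\frac{p(0)}{a(0)}\int B^4+O(\varepsilon\delta+\varepsilon^2)\simeq\varepsilon .$$
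The formula for $X'$ follows from (2.3), (2.4) and (4.6). Finally, we use the conservation of energy, (4.2), and (2.6) with $\zeta=1/a$:
$$K\varepsilon^{3/4}\ge\int\frac{e(w)}a=\int\frac{e(v)}a-\frac{4\beta^3\sigma(\theta)}{3a(0)}+O(\varepsilon).$$
Since $\int e(v)/a\ge-K\delta^3$, we get $\sigma(\theta)\ge-K\varepsilon^{3/5}$. ∎

### 4.2. Virial estimate for the remainder

In the original variables, define
$$y:=M^{1/2}(x-X),\qquad\psi:=\frac{2+\tanh y}{a(x)},\qquad\chi:=\frac1{\cosh^2y},\qquad g:=\chi\psi p,$$
and
$$\mathcal F:=\int\psi v^2,\qquad\mathcal N:=\int g\,v\,\Phi .$$
Note that $\mathcal F\simeq\|v\|^2$. Under the rescaling, $\mathcal F$, $\mathcal N$ and $M$ are all multiplied by $\varepsilon$. The rescaled $\mathcal N$ is $O(\varepsilon)$, so $|\mathcal N|\le K$ in the original variables.

**Lemma 4.3 (Corrected virial estimate).** *On $[0,T^*)$, in the original variables,*
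$$(\mathcal F-2\mathcal N)'\le\frac{M'}{4M}\,\mathcal F+KM^{5/2}.\tag{4.7}$$

*Proof.* We pass to the rescaled variables and put $h:=\varepsilon^{1/2}$. At $t=0$,
$$y=hx,\qquad y_t=-hX'+\tfrac12M'y,$$
and we must prove that $(\mathcal F-2\mathcal N)'\le\frac14M'\mathcal F+K\varepsilon^{3/2}$.

Let $\mathcal D:=\int\chi v_x^2$, so that $\mathcal D\le K$. We denote by $\mathcal R$ any quantity which is $O(\varepsilon\mathcal D^{1/2}+\varepsilon^{3/2})$. By (2.3),
$$v_t=\mathcal K(v)+\dot v,\qquad\dot v=f-\dot\Phi_x,\qquad\Phi_t=-(\Phi_{xxx}+2w^3-2v^3)+\dot\Phi .\tag{4.8}$$
We split $\psi=\chi\psi+\zeta$, where $\zeta:=(1-\chi)\psi$ satisfies $\zeta(0)=0$ and $|\zeta_x|\le Kh$. Kato's identity
$$2v\,\mathcal K(v)=-\big((v^2)_{xx}-3e(v)\big)_x\tag{4.9}$$
gives
$$\mathcal F'=\int\psi_tv^2+\int\big(\psi_{xxx}v^2-3\psi_xe(v)\big)+2\int\zeta v\dot v+2\int\chi\psi v\dot v=:\mathrm I+\mathrm{II}+\mathrm{III}+\mathrm{IV}.$$

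**Step 1. Motion of the weight.** One has $\psi_t=\chi y_t/a$ and $y\chi\le\frac12(2+\tanh y)$. By Lemma 4.2 and (4.5),
$$\mathrm I\le\tfrac14M'\mathcal F+Kh\,\varepsilon^{3/5}\delta^2\le\tfrac14M'\mathcal F+K\varepsilon^{3/2}.$$

**Step 2. The flux.** Here $|\psi_{xxx}|\le Kh^3$ and $\psi_x=h\chi/a+2p\psi$. Moreover,
$$h\int\chi v^4\le h\delta^2\int|(\chi v^2)_x|\le2h\delta^3\mathcal D^{1/2}+2h^2\delta^4=\mathcal R,$$
and $\int p\chi\psi\,e(v)=O(\varepsilon\mathcal D+\varepsilon\delta^3)=\mathcal R$. Hence
$$\mathrm{II}\le-\frac hK\,\mathcal D-6\int p\zeta\,e(v)+\mathcal R .$$

**Step 3. The perturbation away from the breather.** Since $\zeta(0)=0$, (2.7) and (4.6) give
$$\mathrm{III}=2\int\zeta wf+O(h\varepsilon)=6\int p\zeta\,e(w)+2\int p\zeta\,w^4+O(h\varepsilon).$$
Since $|\zeta|\le K\min(1,h|x|)$ and $B$ is exponentially localized, (4.5) gives $\int|\zeta|w^4\le K(h+\delta^3)\le Kh$. Applying (2.6) with the weight $p\zeta$, we obtain
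$$\mathrm{III}=6\int p\zeta\,e(v)+O(\varepsilon^{3/2}).$$
This cancels the second term in Step 2.

**Step 4. The perturbation near the breather.** By (4.6), (4.8) and an integration by parts,
$$\mathrm{IV}=\int(\chi\psi v)_x\,(6pw_x+2\dot\Phi)-4\int g\,v\,w^3+O(\varepsilon^2).$$
We have $\|(\chi\psi v)_x\|\le K(\mathcal D^{1/2}+h)$, and $\|pw_x\|+\|\dot\Phi\|\le K\varepsilon$ by (2.4). So
$$\mathrm{IV}=-4\int g\,v\,w^3+\mathcal R .$$

**Step 5. The correction.** We have $|g|\le K\varepsilon$. The functions $g_t,g_x,g_{xx},g_{xxx}$ are $O(h\varepsilon)$, and $\|\dot v\|_{H^{-1}}+\|\dot\Phi\|\le K\varepsilon$. Thus (4.8) gives
$$\mathcal N'=\int\big[(g\Phi)_{xxx}-g\Phi_{xxx}\big]v+2\int(g\Phi)_xv^3+2\int gv^4-2\int g\,v\,w^3+O(h\varepsilon).$$
The bracket involves at most two derivatives of $\Phi$, so it is $O(h\varepsilon)$ in $L^2$. By (4.5), the next two integrals are $O(\varepsilon\delta^{5/2})=O(\varepsilon^{3/2})$. Therefore
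$$\mathcal N'=-2\int g\,v\,w^3+O(\varepsilon^{3/2}).$$

Collecting the five steps,
$$(\mathcal F-2\mathcal N)'\le\tfrac14M'\mathcal F-\frac hK\,\mathcal D+K\varepsilon\mathcal D^{1/2}+K\varepsilon^{3/2}.$$
The sum of the two middle terms is at most $K\varepsilon^2/h=K\varepsilon^{3/2}$. This proves (4.7). ∎

Now set $\mathcal G:=\mathcal F-2\mathcal N$, in the original variables. Since $|\mathcal N|\le K$ and $M'\simeq M^3$, (4.7) implies
$$(M^{-1/4}\mathcal G)'\le KM^{-3/4}M'.$$
Also $\mathcal G(0)\le KM(0)^{1/2}$, and $M$ is increasing. Integration gives $\mathcal G\le KM^{1/2}$. Hence (4.3) holds on $[0,T^*)$.

### 4.3. End of the proof of Proposition 4.1

In the rescaled variables, (4.3) reads $\delta\le K\varepsilon^{1/4}$. Let $Y$ be either $B$ or $B_{xx}+2B^3$. Moving the derivatives in (4.6) onto $Y$, we find
$$\int Yf=-p(0)\int Y\,(3B_{xx}+2B^3)+O(\varepsilon^{5/4}).$$
We insert this in (2.5), use (2.3), and return to the original variables. In view of (3.1), this gives the first two equations of (3.3). The equation for $\gamma$ follows from item 3 of Proposition 2.2. The remaining relations are contained in Lemma 4.2.

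Lemma 3.1 now applies on $[0,T^*)$. By (3.5), $X$ and $\theta$ stay in compact subsets of the interiors of $I$ and $\Lambda$. The mass is increasing. For $\beta_0$ large, (4.3) gives
$$\|v\|\le\tfrac12M^{3/10},\qquad\|w-B\|\le\tfrac12\delta_0\beta^{1/2}.$$
Every condition in (4.4) is thus strictly improved, and $T^*=T$ by continuity.

Finally, let $u_0\in H^1$ satisfy (1.9). Approximate it in $H^1$ by data in $H^\infty$, which also satisfy (1.9). The corresponding solutions converge in $H^1$, uniformly on compact subintervals of $[0,T)$. The parameters are continuous functions of $w$, and all constants above are uniform. So the bounds, and the integrated form of (3.3), pass to the limit. ∎

## 5. Proof of the Main Theorems

**Proof of Theorem 1.2.** Proposition 4.1 and Lemma 3.1 give $T\le K\beta_0^{-2}$. By Proposition 2.1, $M\to+\infty$ as $t\uparrow T$. The second part of Lemma 3.1 and the bound $|\rho-X|\le K/\beta$ then give items 1 and 3.

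Let $U(t)$ be the rescaled solution appearing in (1.10), and let $B_*(t):=B(1,\frac\pi3,\gamma(t),0)$. From (4.3), $\theta\to\frac\pi3$ and $\rho\to x_T$, we get $\|U-B_*\|\to0$. By (1.4), $U$ is bounded in $H^1$, so $U-B_*\to0$ in $L^4$ as well. The conservation of energy gives
$$\int U_x^2-\int\frac{a(\rho+x/\beta)}{a(x_T)}\,U^4=\frac{a(x_T)}{\beta^3}\,(E-\lambda M)\to0 .$$
Since $\int e(B_*)=0$, we deduce that $\|U_x\|^2-\|\partial_xB_*\|^2\to0$. Moreover,
$$\int(U-B_*)_x\,\partial_xB_*=-\int(U-B_*)\,\partial_x^2B_*\to0 .$$
Hence $\|(U-B_*)_x\|\to0$, which proves (1.10). Together with (1.8) and (1.11), this gives the asymptotics of $\|u(t)\|_{L^2}$.

For the gradient, (1.10) gives
$$\|u_x(t)\|=\sqrt{2/a(x_T)}\;\beta^{3/2}\big(\|\partial_xB_*(t)\|+o(1)\big).$$
Thus the multiple of $(T-t)^{-3/4}$ in the statement is a positive periodic function of the phase $\gamma(t)$, and $\|u_x(t)\|\simeq(T-t)^{-3/4}$. ∎

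**Proof of Theorem 1.1.** If $a'\ge0$, the mass is nonincreasing by (1.3), and Proposition 2.1 gives existence for all positive times, as in [Mu1]. If $a'(x_0)<0$ for some $x_0$, we apply Theorem 1.2 with $x_*=x_0$ and $\theta_0=\frac\pi3$. By Remark 1.1, this gives a nonempty open set of data leading to blow-up. The statement for negative times follows because $u(-t,-x)$ solves (1.1) with coefficient $a(-x)$. ∎

## Appendix A. Proof of Proposition 2.2

Given $w\in L^2$, we look for $\Phi\in H^2$, $\beta>0$ and $\kappa>\beta^2$ such that
$$b_x=Sd-\kappa\sin\Phi,\tag{A.1}$$
where
$$b:=\Phi_x,\qquad v:=w-b,\qquad S:=w+v,\qquad d:=2\beta-\int_{-\infty}^xSb .$$
We then define $\alpha>0$ and $\theta$ by $\kappa=\alpha^2+\beta^2$ and $\alpha=\beta\cot\theta$. System (A.1) is a real form of the composition of two classical Bäcklund transformations with parameters $\beta\pm i\alpha$; see [La, AM2]. We verify directly all the properties that we use. We abbreviate $P:=\kappa\sin\Phi$ and $C:=\kappa\cos\Phi$, so that
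$$d_x=-Sb=v^2-w^2,\qquad P_x=Cb,\qquad C_x=-Pb .$$

**Step 1. Breathers solve (A.1) with $v=0$.** Take $\rho=0$ and
$$F:=\alpha\cosh(\beta x)+i\beta\sin(\alpha x+\gamma),\qquad\Phi:=2\arg F .$$
Then $b=B$. Define a real function $d$ by $2F'/F=-d+ib$, so that $d(\mp\infty)=\pm2\beta$. One checks that
$$\frac{2F''}F=\beta^2-\alpha^2+\kappa e^{-i\Phi},\qquad|F'|^2=\operatorname{Re}(F''\bar F).$$
The second identity means that $\operatorname{Re}(2F''/F)=\frac12(b^2+d^2)$. Taking real and imaginary parts in
$$-d_x+ib_x=\frac{2F''}F-\frac12(d-ib)^2,$$
we get $d_x=-b^2$ and $b_x=bd-P$, as required.

**Step 2. Trace formulas.** Consider a solution of (A.1) with $d(+\infty)<0$. The derivative of $b^2+d^2-2C$ vanishes, so
$$b^2+d^2=4\beta^2-2\kappa(1-\cos\Phi).\tag{A.2}$$
Hence $d(+\infty)=-2\beta$. If $w\in H^1$, then (A.1) and (A.2) give
$$e(w)-e(v)=S_xb_x-\tfrac12Sb\,(S^2+b^2)=G_x,$$
where
$$G:=\tfrac12S^2d-SP-\tfrac16d^3+(\beta^2-\alpha^2)d .$$
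Since $G(\mp\infty)=\pm\frac23\beta^3\sigma(\theta)$, we obtain
$$\int w^2-\int v^2=4\beta,\qquad\int e(w)-\int e(v)=-\frac43\beta^3\sigma(\theta).\tag{A.3}$$
In particular, (1.8) holds.

**Step 3. Solvability near a breather.** We use the following standard fact [KP, Chapter 3]. Suppose that the smooth coefficients of $\partial_x^2+p_1\partial_x+p_0$ converge exponentially at $\pm\infty$, and that neither limiting characteristic polynomial has a root on the imaginary axis. Then this operator is Fredholm from $H^2$ to $L^2$.

The map $(w,\Phi,\beta,\kappa)\mapsto b_x-Sd+\kappa\sin\Phi$ is smooth from $L^2\times H^2\times\mathbb R^2$ to $L^2$. For a variation $\dot w=f$, one has
$$\dot d=2\dot\beta-2\int_{-\infty}^x(bf+v\dot\Phi_x).\tag{A.4}$$
The linearization of (A.1) is therefore $T_w(\dot\Phi,\dot\beta,\dot\kappa)=R_wf$, where
$$T_w(\dot\Phi,\dot\beta,\dot\kappa):=\dot\Phi_{xx}+d\dot\Phi_x+C\dot\Phi-2\dot\beta S+\dot\kappa\sin\Phi+2S\int_{-\infty}^xv\dot\Phi_x,$$
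$$R_wf:=2df-2S\int_{-\infty}^xbf .$$
At a breather $w=B$, this reduces to
$$T_B(\dot\Phi,\dot\beta,\dot\kappa)=L\dot\Phi-2\dot\beta B+\dot\kappa\sin\Phi,\qquad L:=\partial_x^2+d\,\partial_x+C .$$
The limiting characteristic roots of $L$ are $\beta\pm i\alpha$ at $+\infty$ and $-\beta\pm i\alpha$ at $-\infty$. Thus $L$ is Fredholm. It is injective, since every nonzero solution of $Lz=0$ grows at $+\infty$.

Using $d_x=-b^2$ and $b_x=bd-P$, one checks that $z=B$ and $z=\sin\Phi$ both solve the adjoint equation
$$z_{xx}-(dz)_x+Cz=0 .$$
They are linearly independent, as their behavior at $+\infty$ shows. Since the equation has order two, they span the orthogonal complement of the range of $L$. Hence $T_B:H^2\times\mathbb R^2\to L^2$ is an isomorphism. The implicit function theorem gives a smooth, locally unique solution $(\Phi,\beta,\kappa)$ of (A.1) for $w$ near $B$.

As $x\to+\infty$, the function $\Phi$ of a breather equals
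$$\operatorname{Im}\big(4\tan\theta\;e^{(\beta-i\alpha)\rho+i\gamma}\,e^{-(\beta-i\alpha)x}\big)+O(e^{-2\beta x}),$$
and this expansion can be differentiated in the parameters. So (1.6) is an injective immersion. Modulo the symmetries, the breathers with angle in a compact neighborhood of $\Lambda$ form a compact set. It follows that two such breathers which are close in $L^2$ have close parameters, and that the constants in the implicit function theorem are uniform.

By local uniqueness, the local solutions therefore define a single map on $\mathcal U$, for $\delta_0$ small. This map commutes with the symmetries and satisfies the first bound in (2.2). Also $d(+\infty)<0$ by continuity, so Step 2 applies. In the remaining steps we normalize $\bar\beta\simeq1$ and $|\bar\rho|\le K$.

**Step 4. Modulation and coercivity.** By the implicit function theorem, there is a unique breather $\hat B$ near $w$ such that $r:=w-\hat B$ is orthogonal to the four parameter derivatives $\partial_j\hat B$. We let $\gamma,\rho$ be the phase and the center of $\hat B$. The scale and the angle of $\hat B$ differ from $\beta,\theta$ by $O(\|r\|)$, so $\|w-B\|\le K\|r\|$.

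We claim that $\|r\|\le K\|v\|$. Take derivatives at $\hat B$ in the direction $r$. Then
$$v=\dot v+O_{L^2}(\|r\|^2),\qquad r=\dot v+\dot\Phi_x ,$$
and consequently
$$T_{\hat B}(\dot\Phi,\dot\beta,\dot\kappa)-R_{\hat B}\dot\Phi_x=R_{\hat B}\dot v .$$
The operator on the left is a compact perturbation of $\partial_x^2-d\,\partial_x+C$. Hence it is Fredholm from $H^2\times\mathbb R^2$ to $L^2$.

For an element of its kernel, $(\dot\Phi,\dot b,\dot d)$ solves a linear first order system of three equations with the parameter $\dot\kappa$, and $2\dot\beta=\dot d(-\infty)$. So the kernel has dimension at most four. By Step 1, it is spanned by the four parameter derivatives of the breather family.

Therefore $\dot\Phi_x$, and hence $r$, lies within $K\|\dot v\|$ of the span of the $\partial_j\hat B$. The constant is uniform because the kernel has constant dimension. By orthogonality, $\|r\|\le K\|\dot v\|\le K\|v\|+K\|r\|^2$, which proves the claim.

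Differentiating the orthogonality conditions in a direction $f$, we see that the parameters $\pi_k$ of $\hat B$ satisfy
$$\sum_k\Big[\int\partial_j\hat B\,\partial_k\hat B+O(\|r\|)\Big]\dot\pi_k=\int f\,\partial_j\hat B .$$
This gives $|\dot\gamma|\le K\|f\|_{H^{-1}}$. If $f=\mathcal K(w)$ and $\|w\|_{H^1}\le K$, the right side equals $\int\mathcal K(\hat B)\,\partial_j\hat B+O(\|r\|)$. Then (1.7) gives $\dot\gamma=-\frac13\beta^3\sigma'(\theta)+O(\|v\|)$.

**Step 5. Derivatives in $H^{-1}$.** The operator $T_B$ is also an isomorphism from $H^1\times\mathbb R^2$ to $H^{-1}$. Indeed, elements of its kernel are in $H^2$, and $z+L(1-\partial_x^2)^{-1}z\in L^2$ for every $z\in H^{-1}$.

The quantities
$$(\Phi,S,v,d,d_x)\in H^2\times L^2\times L^2\times L^\infty\times L^2$$
are Lipschitz functions of $w\in L^2$. Hence $T_w-T_B$ has norm $O(\|v\|)$ from $H^1\times\mathbb R^2$ to $L^2$. The adjoint of $R_w$ is
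$$z\mapsto2dz-2b\int_x^{\infty}Sz .$$
It is bounded on $H^1$, with Lipschitz dependence on $w$. It follows that
$$\|\dot\Phi\|_{H^1}+|\dot\beta|+|\dot\kappa|\le K\|f\|_{H^{-1}},\tag{A.5}$$
and that the derivatives of $(\beta,\kappa)$ at $w$ and at $B$ differ by $O(\|v\|\,\|f\|_{H^{-1}})$.

At $B$ we have $v=0$. Differentiating (A.3) there gives (2.5) with no error term. This proves (2.5) in general.

**Step 6. The position and the localized formulas.** Put $D:=d+2\beta\operatorname{sgn}x$. There is $R\le K$ such that $\mp d\ge\beta$ for $\pm x\ge R$. In that region, (A.2) gives
$$D=-\frac{b^2+2\kappa(1-\cos\Phi)}{d\mp2\beta}.\tag{A.6}$$
So $D$ is a smooth, bounded function of $w$ with values in $L^1$.

Write $f=f_0+\partial_xf_1$ with $\|f_0\|+\|f_1\|\le K\|f\|_{H^{-1}}$. Integrating by parts in (A.4), we see that $\dot d$ has norm at most $K\|f\|_{H^{-1}}$ in $L^2+L^\infty$. The numerator in (A.6) is bounded in $L^1\cap L^2$, and by (A.5) its derivative is $O(\|f\|_{H^{-1}})$ in $L^1$. Consequently,
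$$\|D\|_{L^1}+\big\|G+\tfrac23\beta^3\sigma(\theta)\operatorname{sgn}x\big\|_{L^1}\le K,\qquad\|\dot D\|_{L^1}\le K\|f\|_{H^{-1}}.\tag{A.7}$$
Define
$$X:=\frac1{4\beta}\int D .$$
Equivalently, $\int\big(d+2\beta\operatorname{sgn}(x-X)\big)\,dx=0$, so $X$ commutes with the symmetries. The bounds on $X$ and $\dot X$ in (2.2) and (2.4) follow from (A.7). Formulas (2.6) and (2.7) follow from (A.7) by integrating by parts in
$$e(w)-e(v)=G_x,\qquad2(wf-v\dot v)=-\dot d_x .$$

**Step 7. The mKdV direction.** Let $w\in H^\infty$. Then $\Phi\in H^\infty$ by (A.1). Since $T_w$ is invertible, it suffices to check that
$$\dot w=\mathcal K(w),\qquad\dot\Phi=-(b_{xx}+2w^3-2v^3),\qquad\dot\beta=\dot\kappa=0$$
solves the linearized equation, which now reads
$$\dot b_x=\dot Sd+S\dot d-C\dot\Phi .\tag{A.8}$$
With this choice $\dot v=\mathcal K(v)$, and (4.9) gives
$$\dot d=(Sb)_{xx}-3\big(e(w)-e(v)\big).\tag{A.9}$$
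Put
$$W:=S_{xx}+\tfrac12S^3+\tfrac32Sb^2,\qquad H:=\tfrac12(S^2+b^2)-C .$$
Then $\dot S=-W_x$, and (A.1) yields
$$b_{xx}=S_xd-S^2b-Cb,\qquad H_x=S(S_x+bd).$$
Using $2w^3-2v^3=\frac32S^2b+\frac12b^3$, we find
$$\dot\Phi=-S_xd-Hb,\qquad\dot b=-(W-CS)\,d+HP,\qquad\dot d=(W-CS)\,b+S_xP .$$
Differentiating $\dot b$ once more,
$$\begin{aligned}\dot b_x&=-W_xd+(CS_x-PbS)\,d+(W-CS)\,Sb+S(S_x+bd)\,P+HCb\\&=\dot Sd+S\dot d+C(S_xd+Hb).\end{aligned}$$
This is (A.8). Finally, (A.9) and (A.3) give $4\beta\dot X=\int\dot d=4\beta^3\sigma(\theta)$. This proves (2.3) and completes the proof. ∎

## Appendix B. Some identities related to the breather

**Lemma B.1 (Averages over the phase).** *For $B=B(1,\theta,\gamma,0)$,*
$$\Big\langle\int B^4\Big\rangle=\frac83\sigma+\frac43\theta\sigma',\qquad\Big\langle\int(B_{xx}+2B^3)(3B_{xx}+2B^3)\Big\rangle=\frac43\sigma^2 .$$
*As a consequence, (3.2) holds.*

*Proof.* Let $\Phi$ be the decaying primitive of $B$. By (1.5) and (1.7),
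$$\sigma B+\tfrac13\sigma'\,\Phi_\gamma=B_{xx}+2B^3 .$$
Multiplying by $B$ and using (1.8), we get
$$\int B^4=\frac83\sigma+\frac13\sigma'\int\Phi_\gamma\Phi_x .$$
Write $\Phi=\hat\Phi(x,\alpha x+\gamma)$, where
$$\hat\Phi(x,s)=2\arctan(m(x)\sin s),\qquad m(x)=\frac{\tan\theta}{\cosh x}.$$
The product $\hat\Phi_s\hat\Phi_x$ is odd in $s$, and the mean of $\hat\Phi_s^2$ over $s$ is $2m^2/\sqrt{1+m^2}$. With $z=\tanh x$ and $\alpha=\cot\theta$, this gives
$$\Big\langle\int\Phi_\gamma\Phi_x\Big\rangle=\alpha\int\frac{2m^2}{\sqrt{1+m^2}}\,dx=2\int_{-1}^1\frac{\sin\theta\,dz}{\sqrt{1-z^2\sin^2\theta}}=4\theta .$$
This proves the first identity.

Smooth, rapidly decaying solutions of (1.5) satisfy
$$\frac d{dt}\int x\,e(w)=-\int(w_{xx}+2w^3)(3w_{xx}+2w^3).$$
For a breather of scale $1$, the mean of the left side over one period is $\sigma\int e(B)=-\frac43\sigma^2$. This proves the second identity.

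Finally, (3.1) gives $A_1=\frac32\int e(B)+\frac12\int B^4$, so $\langle A_1\rangle=\frac23(\theta\sigma'-\sigma)$. It also gives $3\sigma\langle A_1\rangle+\sigma'\langle A_2\rangle=-2\sigma^2$, whence $\langle A_2\rangle=-2\theta\sigma$. ∎

## References

[AM1] M. A. Alejo and C. Muñoz, *Nonlinear stability of mKdV breathers*, Comm. Math. Phys. 324 (2013), 233–262.

[AM2] M. A. Alejo and C. Muñoz, *Dynamics of complex-valued modified KdV solitons with applications to the stability of breathers*, Anal. PDE 8 (2015), 629–674.

[DJ] S. I. Dejak and B. L. G. Jonsson, *Long-time dynamics of variable coefficient modified Korteweg–de Vries solitary waves*, J. Math. Phys. 47 (2006), 072703.

[HRSY] C. Haight, S. Roudenko, D. Son and K. Yang, *Robustness of mKdV breathers: a numerical perspective*, arXiv:2609.27080.

[HPZ] J. Holmer, G. Perelman and M. Zworski, *Effective dynamics of double solitons for perturbed mKdV*, Comm. Math. Phys. 305 (2011), 363–425.

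[KP] T. Kapitula and K. Promislow, *Spectral and Dynamical Stability of Nonlinear Waves*, Springer, 2013.

[Ka] T. Kato, *On the Cauchy problem for the (generalized) Korteweg–de Vries equation*, Adv. Math. Suppl. Stud. 8 (1983), 93–128.

[KPV] C. E. Kenig, G. Ponce and L. Vega, *Well-posedness and scattering results for the generalized Korteweg–de Vries equation via the contraction principle*, Comm. Pure Appl. Math. 46 (1993), 527–620.

[La] G. L. Lamb, *Elements of Soliton Theory*, Wiley, 1980.

[MM] Y. Martel and F. Merle, *Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation*, J. Amer. Math. Soc. 15 (2002), 617–664.

[MMR] Y. Martel, F. Merle and P. Raphaël, *Blow up for the critical generalized Korteweg–de Vries equation. I: Dynamics near the soliton*, Acta Math. 212 (2014), 59–140.

[Me] F. Merle, *Existence of blow-up solutions in the energy space for the critical generalized KdV equation*, J. Amer. Math. Soc. 14 (2001), 555–578.

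[MV] F. Merle and L. Vega, *$L^2$ stability of solitons for KdV equation*, Int. Math. Res. Not. (2003), no. 13, 735–753.

[MP] T. Mizumachi and D. Pelinovsky, *Bäcklund transformation and $L^2$-stability of NLS solitons*, Int. Math. Res. Not. (2012), no. 9, 2034–2067.

[MTZ] L. Molinet, R. Talhouk and I. Zaiter, *On well-posedness for some Korteweg–de Vries type equations with variable coefficients*, arXiv:2108.11104.

[Mu1] C. Muñoz, *On the soliton dynamics under slowly varying medium for generalized Korteweg–de Vries equations*, Anal. PDE 4 (2011), 573–638.

[Mu2] C. Muñoz, *Dynamics of soliton-like solutions for slowly varying, generalized gKdV equations: refraction vs. reflection*, arXiv:1009.4905.

[Wa] M. Wadati, *The modified Korteweg–de Vries equation*, J. Phys. Soc. Japan 34 (1973), 1289–1296.
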